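# Non-integrability of the small oscillations of the double pendulum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be the Hamiltonian of the planar double pendulum. We prove that, for every ratio of the lengths and all but countably many ratios of the masses, $H$ is not Liouville integrable in any neighbourhood of the stable equilibrium, even in class $C^1$. For the same parameters the Birkhoff normalization diverges, and all but countably many sufficiently low energy levels carry no non-constant analytic first integral. The main step is a $p$-adic proof that the leading resonant term is non-zero at a dense set of resonances.

## 1. Introduction

Let $H$ be a real-analytic Hamiltonian with a non-degenerate minimum $H(0)=0$ at the origin of $\mathbb R^4$. In suitable symplectic coordinates its quadratic part is $\omega_1I_1+\omega_2I_2$, where $I_1,I_2$ are the actions of two harmonic oscillators. We assume $0<\omega_1<\omega_2$, and we call $\rho=\omega_1/\omega_2$ the *frequency ratio*. A classical problem is to decide whether the small oscillations of $H$ are integrable, that is, whether $H$ has a second first integral near the origin. For irrational $\rho$ there is no formal obstruction:

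**Theorem 1.1.** (Birkhoff [B]) *If $\rho$ is irrational, a formal symplectic change of coordinates transforms $H$ into a power series in $I_1,I_2$.*

Such a change of coordinates is called a *Birkhoff normalization*. Its convergence is equivalent to analytic integrability, and it is exceptional:

**Theorem 1.2.** (Rüssmann, 1964 [Rü]; Ito, 1989 [It]) *If $\rho$ is irrational, then $H$ has a convergent Birkhoff normalization if and only if it has an analytic first integral $F$ near the origin with $dH\wedge dF\not\equiv0$.*

**Theorem 1.3.** (Siegel, 1954 [S]) *For a generic analytic Hamiltonian with a given non-resonant quadratic part, every Birkhoff normalization diverges.*

Krikorian [K] proved that even the normal form generically diverges. These results leave the problem open for a given mechanical system, which has only a few parameters.

In this paper we study the *double pendulum*. It consists of two point masses carried by weightless rods in a vertical plane. We choose units in which gravity, the lower mass and the length of the upper rod are equal to $1$. The upper mass is $\sigma^2$, and the lower rod has length $\ell$. If $\theta_1,\theta_2$ are the angles of the rods with the downward vertical, the Lagrangian is
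$$\tfrac12(1+\sigma^2)\dot\theta_1^2+\ell\cos(\theta_1-\theta_2)\,\dot\theta_1\dot\theta_2+\tfrac12\ell^2\dot\theta_2^2-V,$$
where $V=(1+\sigma^2)(1-\cos\theta_1)+\ell(1-\cos\theta_2)$.

Non-integrability has been studied for this system and its variants in several regimes. Burov [Bu] and Dullin [D] applied Melnikov's method near integrable limits, and Ivanov [Iv] treated the limit of a light lower mass. Bolotin and Negrini [BN] gave a variational proof, for a range of parameters, at energies close to that of the upright position. Stachowiak and Szumiński [SS] applied differential Galois theory to constrained double pendula. To our knowledge, none of the published arguments applies when the parameters are fixed and the energy tends to zero. In that regime the system is, for irrational $\rho$, integrable to all orders, and most orbits are quasi-periodic.

For small $E>0$, let $m_E$ be the normalized Liouville measure on the three-sphere $\{H=E\}$. Put
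$$\delta(E)=\sup_F\ m_E\{dF\ne0\},$$
where $F$ runs over the $C^1$ functions on $\{H=E\}$ that are invariant under the flow.

**Definition 1.1.** We say that $H$ is *strongly non-integrable at the origin* if there is a countable set $\mathcal E$ such that $\delta(E)\to0$ as $E\to0$ with $E\notin\mathcal E$.

Our main result is the following.

**Theorem 1.4.** *For every $\ell>0$ there is a countable set $\mathcal C_\ell\subset(0,\infty)$ such that, for all $\sigma\notin\mathcal C_\ell$, the double pendulum is strongly non-integrable at its stable equilibrium.*

We include in $\mathcal C_\ell$ the countably many values of $\sigma$ for which $\rho$ is rational.

**Corollary 1.5.** *Let $\ell>0$ and $\sigma\notin\mathcal C_\ell$. Then:*

(i) *all but countably many sufficiently low energy levels carry no non-constant analytic first integral;*

(ii) *if $F$ is a $C^1$ first integral near the stable equilibrium, then $dH\wedge dF$ vanishes on a set of Lebesgue density $1$ at the equilibrium;*

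(iii) *every Birkhoff normalization at the stable equilibrium diverges.*

We shall deduce Theorem 1.4 from a general criterion, which requires two more definitions.

**Definition 1.2.** Let $\rho$ be irrational. Write the Birkhoff normal form as $E_1+E_2+h(E_1,E_2)+\cdots$, where $E_j=\omega_jI_j$ and $h$ is a quadratic form. The *twist* of $H$ is the number $h(1,-1)$.

**Definition 1.3.** Let $\rho=q/n$ in lowest terms. We say that this resonance is *obstructed* if there is no formal complex Lagrangian surface through the origin such that:

(i) its tangent plane is the sum of the eigenlines of the linearized vector field with eigenvalues $i\omega_1$ and $-i\omega_2$;

(ii) the restriction of $H$ to it has no terms of degree $\le n+q$.

**Theorem 1.6.** *Let $J\subset(0,1)$ be an open interval. Let $\{H_\rho\}_{\rho\in J}$ be a real-analytic family of Hamiltonians as above, with $H_\rho$ of frequency ratio $\rho$. Assume that the twist vanishes for at most countably many irrational $\rho$, and that the obstructed resonances are dense in $J$. Then $H_\rho$ is strongly non-integrable at the origin for all but countably many $\rho$.*

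The idea is the following. As Poincaré observed [P], a first integral forces the existence of tori filled with periodic orbits. If such tori exist for too many values of the parameter and of the energy, they can be continued until they shrink to the equilibrium, and the corresponding resonance is not obstructed. The difficulty is then to show that resonances of arbitrarily high order are obstructed. We take $\rho=p^k/n$ with $p$ prime. These ratios are dense in the positive reals, but they are $p$-adically close to $0$. In the limit $\rho\to0$ the upper mass vanishes, and the obstruction can be computed.

Section 2 contains the computation of the frequencies and of the twist. Section 3 is devoted to the continuation of resonant tori. In Section 4 we prove that the obstructed resonances are dense, and in Section 5 we prove the results stated above. Section 6 compares them with known results.

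Throughout the paper we write $\mathbb T=\mathbb R/\mathbb Z$, $L=1+\ell$ and $c=L/\ell$. Finite sets count as countable.

## 2. Frequencies and twist

For the double pendulum, the numbers $\omega_j^{-2}$ are the roots of $\Lambda^2-L\Lambda+\ell\sigma^2/(1+\sigma^2)$. Hence
$$\frac{\rho^2}{(1+\rho^2)^2}=\frac{\ell\,\sigma^2}{L^2(1+\sigma^2)}.\tag{1}$$
For fixed $\ell$, the map $\sigma\mapsto\rho$ is therefore an analytic diffeomorphism from $(0,\infty)$ onto
$$J_\ell=\big(0,\min(\ell^{1/2},\ell^{-1/2})\big),$$
and we may use $\rho$ as the parameter.

We need coordinates suited to small $\sigma$. Let $(R,\psi)$ be the polar coordinates of the lower mass about the pivot, with $\psi$ measured from the downward vertical. Put $s=\sin(\theta_1-\psi)$. Then $(\psi,s)$ are coordinates near the equilibrium, and
$$R=\sqrt{1-s^2}+\sqrt{\ell^2-s^2}=L-\tfrac12cs^2+O(s^4),$$
$$V=L-R\cos\psi+\sigma^2\big(1-\sqrt{1-s^2}\cos\psi+s\sin\psi\big).$$
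Put $s=\sigma\xi$. The kinetic metric $dR^2+R^2d\psi^2+\sigma^2d\theta_1^2$ becomes
$$g\,(d\psi+\sigma^3\gamma\,d\xi)^2+\sigma^4B^2d\xi^2,$$
where
$$g=R^2+\sigma^2,\qquad \gamma=\frac1{g\sqrt{1-s^2}},\qquad B^2=\frac{R_s^2}{\sigma^2}+\frac{R^2}{g(1-s^2)}.$$
Denote the momenta conjugate to $\psi$ and $\xi$ by $P$ and $\sigma^3\Pi$. Then
$$H=\frac{P^2}{2g}+\frac{\sigma^2Z^2}{2B^2}+V,\qquad Z=\Pi-\gamma P.\tag{2}$$

**Lemma 2.1.** *For every $\ell>0$, the twist of the double pendulum extends to an analytic function on $J_\ell$ which is not identically zero.*

*Proof.* Since $H$ is even, $h$ is the average of the quartic part $H_4$ over the invariant tori of the quadratic part $H_2$. This average is analytic on $J_\ell$.

Use the linear coordinates $\psi$, $P$, $s$ and $\zeta=\sigma(\Pi-\gamma(0)P)$, and let $\sigma\to0$. By (2),
$$H_2\to\Big(\frac{P^2}{2L^2}+\frac{L\psi^2}2\Big)+\Big(\frac{\zeta^2}2+\frac{cs^2}2\Big),\qquad \sigma^2H_4\to-\frac{c^2}2s^2\zeta^2 .$$
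The linearized vector field multiplied by $\sigma$ tends to $\zeta\,\partial_s-cs\,\partial_\zeta$. So the planes of the two normal modes tend to the $(\psi,P)$-plane and to the $(s,\zeta)$-plane, and $E_1,E_2$ tend to the two expressions in parentheses.

The average of $s^2\zeta^2$ then tends to $E_2^2/(2c)$. Therefore $\sigma^2h(1,-1)\to-c/4\ne0$. ∎

## 3. Resonant circles

In this section $\{H_\rho\}$ is any real-analytic family parametrized by the frequency ratio. Fix an irrational $\rho_0$ with non-zero twist, and a number $0<\eta<1/6$. Choose small open intervals $J_0\Subset J_1\Subset J_2$ containing $\rho_0$, such that $\overline{J_2}$ contains no $q/n$ with $n+q\le5$.

For $\rho\in J_2$ we normalize $H_\rho$ through degree $5$, analytically in $\rho$. After a dilation of the coordinates by $\varepsilon$, the level $\{H_\rho=\varepsilon^2\}$ becomes
$$E_1+E_2+\varepsilon^2h(E_1,E_2)+O(\varepsilon^4)=1 .$$
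Let $\varphi_1,\varphi_2\in\mathbb T$ be the angles of the two oscillators. On the section $\{\varphi_2=0\}$ we use the coordinates $\varphi=\varphi_1$ and $r=E_1$. For $0<\varepsilon<\varepsilon_0$ the return map is defined near the annulus $\mathbb A=\mathbb T\times[\eta,1-\eta]$, and it has the lift
$$\Phi(\varphi,r)=\big(\varphi+\rho+\varepsilon^2(a+br)+O(\varepsilon^4),\ r+O(\varepsilon^4)\big).\tag{3}$$
Here $a$ and $b=2\rho\,h(1,-1)$ are analytic functions of $\rho$. The map $\Phi$ is exact symplectic and analytic in $(\varphi,r,\rho,\varepsilon)$. The remainders are uniform on a complex neighbourhood of $\mathbb A$.

Replacing $r$ by $1-r$ if necessary, we may assume $b\ge2b_0>0$ on $J_2$. We shall decrease $\varepsilon_0$ several times, always independently of the rotation numbers under consideration.

An *invariant graph* is the graph $\Gamma\subset\mathbb A$ of a continuous function on $\mathbb T$ such that $\Phi(\Gamma)=\Gamma$. The map (3) induces on it an increasing lift $f$ of a circle homeomorphism. For $\nu\in\mathbb R$ put
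$$r_\nu(\rho,\varepsilon)=\frac{\nu-\rho-\varepsilon^2a}{\varepsilon^2b}.$$
The next lemma contains the classical estimates of Birkhoff and Herman (see [H]) in the form we need.

**Lemma 3.1.** *Let $\Gamma$ be an invariant graph with rotation number $\nu$.*

(i) *$\Gamma$ has Lipschitz constant $O(\varepsilon)$ and lies within $O(\varepsilon)$ of $\{r=r_\nu\}$, uniformly in $\Gamma$ and $\rho$.*

(ii) *Let $w=(\varphi,r)$ lie at height $t>0$ above $\Gamma$, and suppose that $w,\dots,\Phi^{n-1}(w)\in\mathbb A$. Then the first coordinate of $\Phi^n(w)$ is at least $f^n(\varphi)+2^{-n}b_0\varepsilon^2t$. The symmetric statement holds below $\Gamma$.*

*Proof.* The difference of two lifted points is transformed under $\Phi$ by an average $M$ of Jacobian matrices. It satisfies
$$M_{11},M_{22}=1+O(\varepsilon^4),\qquad M_{21}=O(\varepsilon^4),\qquad b_0\varepsilon^2\le M_{12}=O(\varepsilon^2).$$
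Let $\kappa$ be the slope of a chord of $\Gamma$. Since $f$ is increasing, $M_{11}+M_{12}\kappa>0$. So the infimum $\kappa_0\le0$ of all such slopes is finite. The image chord has slope at least $\kappa_0$, that is,
$$M_{21}+M_{22}\kappa\ge\kappa_0(M_{11}+M_{12}\kappa).$$
Letting $\kappa\to\kappa_0$ we get $b_0\varepsilon^2\kappa_0^2\le O(\varepsilon^4)(1+|\kappa_0|)$, whence $\kappa_0=O(\varepsilon)$. The same argument for $\Phi^{-1}$ bounds the slopes from above. At some point we have $f(\varphi)-\varphi=\nu$, and there $r=r_\nu+O(\varepsilon^2)$. This proves (i).

For (ii), the point $\Phi(w)$ differs from the point of $\Gamma$ over $f(\varphi)$ by $(M_{12}t,M_{22}t)$. Its first coordinate is thus at least $f(\varphi)+b_0\varepsilon^2t$, and by (i) it lies above $\Gamma$. Also by (i), $f(\varphi')-f(\varphi)\ge(\varphi'-\varphi)/2$ for $\varphi'\ge\varphi$. We conclude by induction. ∎

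**Definition 3.1.** Let $\nu=q/n\in J_1$ be in lowest terms. A *$\nu$-circle* is an invariant graph on which $\Phi^n(\varphi,r)=(\varphi+q,r)$. We put
$$\mathcal T_\nu=\{(\rho,\varepsilon)\in J_2\times(0,\varepsilon_0):\ 2\eta<r_\nu(\rho,\varepsilon)<1-2\eta\},$$
and we denote by $\mathcal R_\nu$ the set of points of $\mathcal T_\nu$ for which a $\nu$-circle exists.

For fixed $\varepsilon$ and $r$, the function $\rho\mapsto\rho+\varepsilon^2(a+br)$ is increasing on $J_2$, and its range contains $J_1$. Hence $(\varepsilon,r_\nu)$ identifies $\mathcal T_\nu$ with the rectangle $(0,\varepsilon_0)\times(2\eta,1-2\eta)$. In particular, $\mathcal T_\nu$ is connected.

The following alternative is a version of a theorem of Arnaud, Massetti and Sorrentino [AMS]; see also [FS]. We give a proof adapted to our setting.

**Proposition 3.2.** *Either $\mathcal R_\nu=\mathcal T_\nu$, or the set $\{\varepsilon:(\rho,\varepsilon)\in\mathcal R_\nu\}$ is countable for all but countably many $\rho$.*

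*Proof.* By Lemma 3.1(ii), each parameter has at most one $\nu$-circle. By Lemma 3.1(i), these circles are uniformly Lipschitz and stay away from $\partial\mathbb A$. Ascoli's theorem then shows that $\mathcal R_\nu$ is closed in $\mathcal T_\nu$, and that the circle depends continuously on the parameter $\pi=(\rho,\varepsilon)\in\mathcal R_\nu$.

Let $\pi_0\in\mathcal R_\nu$, with circle $\Gamma_0$, and write $\Phi^n=(\varphi^{(n)},r^{(n)})$. By Lemma 3.1(ii), $\partial_r\varphi^{(n)}>0$ on $\Gamma_0$. So, for $\pi$ in a small disc about $\pi_0$, the solutions of $\varphi^{(n)}=\varphi+q$ near $\Gamma_0$ form a graph $r=\chi(\varphi,\pi)$, with $\chi$ analytic. Put
$$\Delta(\varphi,\pi)=r^{(n)}\big(\varphi,\chi(\varphi,\pi)\big)-\chi(\varphi,\pi).$$
If $\pi\in\mathcal R_\nu$ is close to $\pi_0$, its circle must be this graph, and so $\Delta(\cdot,\pi)\equiv0$. Conversely, suppose that $\Delta(\cdot,\pi)\equiv0$. Then the graph consists of periodic points. Its image consists of periodic points of the same type close to $\Gamma_0$, so the graph is invariant. Thus near $\pi_0$ we have
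$$\mathcal R_\nu=\{\pi:\Delta(\cdot,\pi)\equiv0\}.$$

By the identity principle, the interior of $\mathcal R_\nu$ is closed in $\mathcal T_\nu$. If $\mathcal R_\nu\neq\mathcal T_\nu$, this interior is therefore empty. We can then cover $\mathcal R_\nu$ by countably many open rectangles, in each of which it lies in the zero set of an analytic function $\Delta_0(\rho,\varepsilon)\not\equiv0$. The values of $\rho$ with $\Delta_0(\rho,\cdot)\equiv0$ are isolated. For every other $\rho$, the zeros of $\Delta_0(\rho,\cdot)$ are isolated. ∎

**Proposition 3.3.** *If the resonance $\nu=q/n$ is obstructed, then $\mathcal R_\nu\ne\mathcal T_\nu$.*

*Proof.* Put $N=n+q\ge 6$ and $z_j=\sqrt{I_j}\,e^{2\pi i\varphi_j}$. For $\rho$ near $\nu$, a further symplectic change of coordinates, tangent to the identity and analytic in $\rho$, gives
$$H_\rho=\tilde h(I_1,I_2)+2\,\mathrm{Re}\big(C(\rho)\,z_1^n\bar z_2^{\,q}\big)+O(|z|^{N+1}),$$
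where $\tilde h$ is a polynomial.

Regard $z_j,\bar z_j$ as independent complex variables. If $C(\nu)=0$, then $H_\nu$ has no terms of degree $\le N$ on the Lagrangian planes $\{\bar z_1=z_2=0\}$ and $\{z_1=\bar z_2=0\}$. One of them contradicts Definition 1.3. Hence $C(\nu)\ne0$.

Take $(\rho,\varepsilon)\in\mathcal T_\nu$ with $r_\nu=1/2$ and let $\varepsilon\to0$, so that $\rho-\nu=O(\varepsilon^2)$. Suppose that there is a $\nu$-circle. The orbits through it are closed, with periods bounded independently of $\varepsilon$. Along each of them the phase $n\varphi_1-q\varphi_2$ varies by $O(\varepsilon^2)$. In the dilated coordinates,
$$\dot I_1=\varepsilon^{N-2}\Big(\pm2n\,I_1^{n/2}I_2^{q/2}\,\mathrm{Im}\big(C(\nu)e^{2\pi i(n\varphi_1-q\varphi_2)}\big)+O(\varepsilon)\Big),$$
with a fixed sign. The new dilated coordinates differ from the old ones by $O(\varepsilon)$. So the circle contains a point where this imaginary part is $|C(\nu)|+O(\varepsilon)$. Then $I_1$ is strictly monotone along a closed orbit, which is absurd. ∎

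## 4. Formal obstructions

We now return to the double pendulum and prove the arithmetic part of our result.

**Theorem 4.1.** *For every $\ell>0$ there is a prime $p$ such that every resonance*
$$\rho=p^k/n\in J_\ell,\qquad k\ge1,\qquad n\equiv1\pmod{2p},$$
*is obstructed. In particular, the obstructed resonances are dense in $J_\ell$.*

We choose a prime $p\equiv7\pmod{24}$, so that $6$ is not a square modulo $p$, and a field embedding $\mathbb C\hookrightarrow\mathbb C_p$ under which $\ell$ and $L$ become units. If $\ell$ is algebraic, any large $p$ in this class and any embedding will do. If $\ell$ is transcendental, we send it to a transcendental element congruent to $1$ modulo $p$.

Let $\mathfrak o$ be the ring of integers of $\mathbb C_p$. *In this section, $O(\tau)$ denotes a series with coefficients in $\tau\mathfrak o$.* Rings of formal series over $\mathfrak o$ are complete for the supremum norm of the coefficients.

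Put $q=p^k$ and $N=n+q$. By (1), we can choose the square roots $\sqrt c$ and $\sqrt L$ so that
$$\sigma=\rho\sqrt c\,\sqrt L\,\big(1+O(p)\big).\tag{4}$$
In particular, $\sigma/q$ is a unit.

We use the variable $u=\tan(\psi/4)$, and a prime denotes $\partial_\psi=\frac14(1+u^2)\partial_u$. Since $\cos\psi,\sin\psi\in\mathbb Z[[u]]$, the series $g^{\pm1},\gamma,B^{\pm1},V$ belong to $\mathfrak o[[u,\xi]]$. The formulas of Section 2 give
$$\begin{aligned}
&g=L^2+\sigma^2(1-Lc\,\xi^2)+O(\sigma^4),\qquad \gamma=L^{-2}+O(\sigma^2),\qquad B=B_0(\xi)+O(\sigma^2),\\
&V=(L+\sigma^2)(1-\cos\psi)+\tfrac12\sigma^2c\,\xi^2\cos\psi+\sigma^3\xi\sin\psi+O(\sigma^4),
\end{aligned}\tag{5}$$
where $B_0(\xi)=\sqrt{1+c^2\xi^2}$. We also put
$$P_*=\frac{4L\sqrt L\,u}{1+u^2},\qquad T=3\cos\psi-2=\frac{1-22u^2+u^4}{(1+u^2)^2}.$$
Then $P_*^2=2L^3(1-\cos\psi)$ and $L^{-2}P_*\partial_\psi=L^{-1/2}u\partial_u$.

The tangent plane in Definition 1.3 projects isomorphically onto the configuration space, because the two normal modes have independent shapes. A surface as in that definition is therefore the graph of $i\,d\widehat W$ for some formal series $\widehat W$. Accordingly we work with
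$$\mathcal H=\frac{P^2}{2g}+\frac{\sigma^2Z^2}{2B^2}-V,$$
regarded as a function of $(\psi,\xi,P,\Pi)$. If $\mathfrak m$ is the ideal generated by $u$ and $\xi$, condition (ii) of Definition 1.3 reads
$$\mathcal H(d\widehat W)\in\mathfrak m^{N+1}.\tag{6}$$
For any two series $W$ and $D$ we have
$$\mathcal H(d(W+D))=\mathcal H(dW)+\mathcal XD+\tfrac12|dD|^2,\tag{7}$$
where $\mathcal X$ is the gradient of $W$ and $|\cdot|^2$ is the quadratic form dual to the kinetic metric.

We first construct an invariant curve in $\{\mathcal H=0\}$. We shall then expand the Hamilton–Jacobi equation in a variable normal to it.

**Lemma 4.2.** *There are odd series $\xi_0,P_0,\Pi_0\in\mathfrak o[[u]]$ such that, on the curve $(\xi,P,\Pi)=(\xi_0,P_0,\Pi_0)$,*
$$\mathcal H=0,\qquad \mathcal H_\Pi=\sigma^3\xi_0'\,\mathcal H_P,\qquad \mathcal H_\xi=-\sigma^3\Pi_0'\,\mathcal H_P.\tag{8}$$
*On this curve $Z=O(\sigma^2)$, $P_0=P_*+O(\sigma^2)$, and*
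$$\xi_0=-\sigma\frac{\sin\psi}{c^2T}+O(\sigma^2).\tag{9}$$

*Proof.* We take as unknowns two odd series $\xi,Z\in\sigma\mathfrak o[[u]]$. The first equation is
$$P^2=g\,(2V-\sigma^2Z^2/B^2).$$
Its right-hand side is $P_*^2+u^2O(\sigma^2)$. So it defines an odd series $P=P_*+O(\sigma^2)$, which is $|\sigma|_p^2$-Lipschitz in $(\xi,Z)$. We then put $\Pi=Z+\gamma P$.

By (5),
$$\sigma^{-2}\mathcal H_\xi=c\,\xi\,(L^{-3}P^2-\cos\psi)-\sigma\sin\psi-Z^2B_\xi/B^3+O(\sigma^2),$$
and $L^{-3}P_*^2-\cos\psi=-T$. The other two equations thus take the form
$$Z=\sigma B^2\mathcal H_P\,\xi',\qquad cT\xi=-\sigma\sin\psi+\sigma\mathcal H_P\Pi'-Z^2B_\xi/B^3+\sigma^2S,$$
where $S$ is an odd series in $(u,\xi,P,Z)$ with coefficients in $\mathfrak o$.

Since $cT$ is a unit, this is a fixed point problem for a contraction of ratio $|\sigma|_p$, and it has a solution. The first equation gives $Z=O(\sigma^2)$. Hence both $\mathcal H_P$ and $\Pi$ are $L^{-2}P_*+O(\sigma^2)$, and $\mathcal H_P\Pi'=L^{-1}\sin\psi+O(\sigma^2)$. As $1-L^{-1}=1/c$, the second equation gives (9). ∎

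From now on we use the coordinates $u$ and $y=\xi-\xi_0(u)$.

**Lemma 4.3.** *There are $W\in\mathfrak m^2$ and $\lambda,A,\Psi\in\mathfrak o[[u]]$ such that, for every $Y\in\mathbb C_p[[u]]$,*
$$\mathcal H\big(d(W+\sigma^3Yy^q)\big)\equiv\sigma^3\lambda\,\big(uY_u-nAY-\Psi\big)\,y^q\pmod{y^{q+1}}.\tag{10}$$
*Moreover:*

(i) *$\lambda$ is a unit, and $A$ is even, with $A(0)=1$ and $A=\sqrt T+O(p)$;*

(ii) *$\Psi$ is odd, and $\Psi_u(0)$ is a unit;*

(iii) *the gradient $\mathcal X$ of $W$ is tangent to $\{y=0\}$. Its eigenvalues at the origin are $\lambda(0)$ along this curve and $-\lambda(0)/\rho$ transversally.*

*Proof.* Define $W_0(u)$ by $W_0'=P_0+\sigma^3\Pi_0\xi_0'$ and $W_0(0)=0$. Consider a series
$$W_0+\sigma^3\big(\Pi_0y+U(u,y)\big),$$
with $U$ divisible by $y^2$. Put $\alpha=U_y$ and $\beta=\sigma U'$, the last derivative being taken at fixed $y$. The momenta defined by this series are
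$$\Pi=\Pi_0+\alpha,\qquad P=P_0+\sigma^3(\Pi_0'y-\xi_0'\alpha)+\sigma^2\beta .$$

Substitute these expressions and $\xi=\xi_0+y$ in $\sigma^{-2}\mathcal H$. The result $K(u,y,\alpha,\beta)$ is a polynomial in $\alpha,\beta$. The three equations (8) say that $K$, $K_\alpha$ and $K_y$ vanish at $y=\alpha=\beta=0$. Hence $K$ belongs to the ideal $(y^2,y\alpha,\alpha^2,\beta)$.

We have $Z=\alpha+O(\sigma^2)$. By (5), the series $\sigma^{-2}(P_0^2/2g-V)$ equals $-\frac12cTy^2+O(\sigma^2)$ up to terms of degree $\le1$ in $y$. Therefore
$$K=\frac{\alpha^2}{2B_0(y+\xi_0)^2}-\frac12cTy^2+\frac{P_*}{L^2}\,\beta+\sigma^2K_1,\tag{11}$$
where $K_1$ has coefficients in $\mathfrak o$ and belongs to the same ideal.

For $G=\sum_jG_j(u)y^j$ put
$$\mathcal JG=\sum_{j=0}^{q-3}\frac{\sigma}{j+2}\,G_j'\,y^j .$$
Since $j+2<p^k$, the operator $\mathcal J$ maps $\mathfrak o[[u,y]]$ into $p\,\mathfrak o[[u,y]]$. By (11), the equation $K(u,y,yG,y^2\mathcal JG)=0$ holds as soon as
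$$G=-B_0(y+\xi_0)\sqrt{cT-2L^{-2}P_*\,\mathcal JG-2\sigma^2y^{-2}K_1(u,y,yG,y^2\mathcal JG)}.\tag{12}$$
Here the square root is the one congruent to $\sqrt c\sqrt T$ modulo $p$. The right-hand side is a contraction of $\mathfrak o[[u,y]]$ of ratio $|p|_p$. Let $G$ be its fixed point. By uniqueness, $G$ is invariant under $(u,y)\mapsto(-u,-y)$.

We need $G$ modulo $p\sigma$. Start from $G^0=-\sqrt{cT}\,B_0(y)$. The primitive $(B_0^3-1)/(3c^2)$ of $yB_0(y)$ has coefficients in $\mathfrak o$, so $\mathcal JG^0=O(\sigma)$. The contraction thus moves $G^0$ by $O(\sigma)$, and so $G=G^0+O(\sigma)$. Inserting this in (12), we find
$$G=-\Big(B_0(y)+\xi_0\frac{dB_0}{dy}\Big)\sqrt{cT-2L^{-2}P_*\,\mathcal JG^0}+O(p\sigma).$$
Both $B_0$ and the radicand are even in $y$, while $q-2$ is odd. Therefore
$$G_{q-2}=-\sqrt{cT}\;\xi_0\,(q-1)\,c^{q-1}\binom{1/2}{j}+O(p\sigma),\qquad j=\frac{q-1}2 .$$
The number
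$$\binom{1/2}{j}=\pm\frac{1}{4^j(q-2)}\binom{q-1}{j}$$
is a unit, because $\binom{p^k-1}{j}\equiv\pm1\pmod p$. By (9), $G_{q-2}/\sigma$ is then an odd element of $\mathfrak o[[u]]$ whose linear coefficient is a unit.

Define $W$ by taking $U=\sum_{j=0}^{q-3}G_jy^{j+2}/(j+2)$. For the series $W+\sigma^3Yy^q$ we have
$$\alpha/y\equiv G+(qY-G_{q-2})\,y^{q-2},\qquad \beta/y^2\equiv\mathcal JG+\sigma Y'y^{q-2}\pmod{y^{q-1}}.$$
Consequently
$$K\equiv\big(A_1\,(qY-G_{q-2})+\sigma A_2Y'\big)\,y^q\pmod{y^{q+1}},$$
with $A_1,A_2\in\mathfrak o[[u]]$ independent of $Y$. By (11), $A_1=-\sqrt{cT}+O(p)$, and $A_1$ is even by symmetry. The series $A_2$ is the value of $\mathcal H_P$ on the curve of Lemma 4.2. So $A_2\partial_\psi=\lambda\,u\partial_u$, with $\lambda=L^{-1/2}+O(p)$ even. This gives (10) with
$$A=-\frac{\rho A_1}{\sigma\lambda},\qquad \Psi=\frac{A_1G_{q-2}}{\sigma\lambda}.$$
Using (4), we obtain (i) and (ii), except for the equality $A(0)=1$.

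The second equation in (8) says that $\mathcal X$ is tangent to $\{y=0\}$. Comparing (7) with (10), we see that its eigenvalues are $\lambda(0)$ and $-\lambda(0)A(0)/\rho$. The quadratic part of $\mathcal H(dW)$ vanishes, so the squares of these eigenvalues are $\omega_1^2$ and $\omega_2^2$ in some order. Hence $A(0)\in\{\pm1,\pm\rho^2\}$. Since $A(0)\equiv1\pmod p$, we get $A(0)=1$, and (iii) follows. ∎

The problem is now reduced to a linear equation in one variable.

**Lemma 4.4.** *The congruence $uY_u-nAY\equiv\Psi\pmod{u^{n+1}}$ has no solution $Y\in\mathbb C_p[[u]]$.*

*Proof.* Put $z=u^2$ and $n=2m+1$, so that $p$ divides $m$. Write
$$-\frac n2(A-1)=\sum_{j\ge1}a_jz^j,\qquad \Theta=\exp\sum_{j\ge1}\frac{a_jz^j}{j}=\sum_{j\ge0}\Theta_jz^j,\qquad \Psi=u\sum_{j\ge0}\Psi_jz^j .$$
The congruence is equivalent to $(u\partial_u-n)(\Theta Y)\equiv\Theta\Psi$. The left-hand side has no term in $u^n$. So a solution can exist only if
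$$\sum_{j=0}^m\Psi_j\Theta_{m-j}=0.\tag{13}$$

By the exponential formula, $j!\,\Theta_j$ is a sum over the permutations of $j$ letters, each cycle of length $i$ contributing a factor $a_i$. In particular $j!\,\Theta_j\in\mathfrak o$. Hence $m!\,\Theta_{m-j}\in p\,\mathfrak o$ for $j\ge1$.

For $j=0$ we use a classical congruence for the cycle index (see [Ri], Chapter 4). Let the group generated by $m/p$ disjoint $p$-cycles act by conjugation on the permutations of $m$ letters. Its non-trivial orbits have cardinality divisible by $p$, and its fixed points are its own elements. Therefore
$$m!\,\Theta_m\equiv(a_1^p-a_p)^{m/p}\pmod p.\tag{14}$$

It remains to compute $a_1$ and $a_p$. We have $\sqrt T=\sqrt Q/(1+z)$ with $Q=1-22z+z^2$. Its coefficient of $z$ is $-12$. Modulo $p$ and $z^{p+1}$,
$$\sqrt Q=Q^{(p+1)/2}\,(Q^{-1/2})^p\equiv Q^{(p+1)/2}(1+11z^p).$$
The polynomial $Q^{(p+1)/2}$ is monic of degree $p+1$. So the coefficient of $z^p$ in $Q^{(p+1)/2}/(1+z)$ is $1-Q(-1)^{(p+1)/2}$. Since $Q(-1)=24$ is not a square modulo $p$, the coefficient of $z^p$ in $\sqrt T$ is congruent to
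$$12-24^{(p+1)/2}\equiv36 .$$

As $n\equiv1\pmod p$, we get $a_1\equiv6$ and $a_p\equiv-18$. Thus $a_1^p-a_p\equiv24$ is a unit. By (14), the sum in (13) multiplied by $m!$ is congruent to $24^{m/p}\Psi_0$, which is a unit by Lemma 4.3(ii). So (13) fails. ∎

*Proof of Theorem 4.1.* Suppose that the resonance is not obstructed, and let $\widehat W\in\mathfrak m^2$ be the corresponding solution of (6). By Lemma 4.3(iii), the graph of $i\,dW$ is tangent to the sum of the eigenlines with eigenvalues $\pm(i\omega_1,-i\omega_2)$. Replacing $\widehat W$ by $-\widehat W$ if necessary, we thus have $D=\widehat W-W\in\mathfrak m^3$.

We claim that $D\in(y^q)+\mathfrak m^d$ for $3\le d\le N+1$. Assume this for some $d\le N$, and write $D=D_1+D_2$ with $D_1\in(y^q)$ and $D_2\in\mathfrak m^d$. The series $\mathcal H(dW)$, $\mathcal XD_1$ and $|dD|^2$ all belong to $(y^q)+\mathfrak m^{d+1}$. By (6) and (7), so does $\mathcal XD_2$.

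On homogeneous polynomials of degree $d$ modulo $y^q$, the linear part of $\mathcal X$ is triangular, with eigenvalues
$$\lambda(0)\,(i-jn/q),\qquad i+j=d,\quad 0\le j<q.$$
They are non-zero, because $n$ and $q$ are coprime. Hence $D_2\in(y^q)+\mathfrak m^{d+1}$, and the claim follows by induction.

We can now write $\widehat W\equiv W+\sigma^3Y(u)y^q$ modulo $(y^{q+1})+\mathfrak m^{N+1}$. By (7), altering $\widehat W$ by an element of this ideal alters $\mathcal H(d\widehat W)$ by an element of the same ideal. So (6) and (10) give
$$uY_u-nAY\equiv\Psi\pmod{u^{n+1}},$$
contradicting Lemma 4.4.

Finally, for fixed $k$ the admissible values of $1/\rho$ are spaced by $2p^{1-k}$. This gives the density. ∎

## 5. Non-integrability

We shall use the KAM theorem near an elliptic equilibrium in the following form (see [SM], §§32–34, and [AKN], §6.3.6).

**Theorem 5.1.** (Kolmogorov, Arnold, Moser) *Let $\Phi$ be the return map* (3), *for a fixed irrational $\rho$ with non-zero twist. Consider the analytic invariant graphs in $\mathbb T\times[3\eta,1-3\eta]$ on which $\Phi$ is analytically conjugate to an irrational rotation. The proportion of this annulus that they cover tends to $1$ as $\varepsilon\to0$.*

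We call these graphs *KAM circles*.

**Lemma 5.2.** *Assume that the obstructed resonances are dense, and let $\rho\in J_0$. Suppose that a $\Phi$-invariant $C^1$ function $F$ has $dF\ne0$ at a point of a KAM circle $\Gamma$. Then $(\rho,\varepsilon)\in\mathcal R_\nu$ for some obstructed $\nu\in J_1$.*

*Proof.* The function $F$ is constant on $\Gamma$. Its Hamiltonian vector field $X_F$ for the form $dr\wedge d\varphi$ is continuous, $\Phi$-invariant and tangent to $\Gamma$. In a coordinate in which $\Phi|_\Gamma$ is an irrational rotation, $X_F$ is constant. Hence it vanishes nowhere on $\Gamma$, and $\partial_rF\ne0$ there.

The nearby level curves of $F$ are therefore invariant $C^1$ graphs, which depend continuously on the level. On each of them $\Phi$ preserves the nowhere vanishing field $X_F$, so it is conjugate to a rotation.

Let $f$ be the lift induced on $\Gamma$. By Lemma 3.1(ii), the lift induced on a level curve above $\Gamma$ exceeds $f$ by at least a positive constant. Since $f$ is conjugate to a translation, the rotation number of that curve is strictly larger. By continuity, the rotation numbers of the curves close to $\Gamma$ fill a non-trivial interval. This interval lies in $J_1$ if $\varepsilon_0$ is small.

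Choose an obstructed resonance $\nu$ in this interval. The corresponding curve is a $\nu$-circle close to $\Gamma$, and Lemma 3.1(i) gives $2\eta<r_\nu<1-2\eta$. ∎

*Proof of Theorem 1.6.* For each $\eta=1/j$ with $j\ge7$, cover the irrational points of $J$ with non-zero twist by countably many intervals $J_0$ as in Section 3. For each of them and each obstructed $\nu\in J_1$, Propositions 3.2 and 3.3 give a countable set of exceptional values of $\rho$. We remove from $J$ all these values, the rationals, and the zeros of the twist.

Fix one of the remaining $\rho$. Let $\mathcal E$ be the set of energies $\varepsilon^2$ such that $(\rho,\varepsilon)$ belongs to one of the sets $\mathcal R_\nu$ just considered. This set is countable.

Fix $\eta=1/j$, and let $E=\varepsilon^2\notin\mathcal E$ be small. Let $F$ be a $C^1$ first integral on $\{H_\rho=E\}$. By Lemma 5.2, the differential of its restriction to the section vanishes on all KAM circles. Since $F$ is invariant under the flow, $dF$ vanishes on the tori that these circles generate.

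As $\varepsilon\to0$, the measure $m_E$ tends to $dr\,d\varphi_1\,d\varphi_2$ with uniformly convergent density on $\{\eta\le r\le1-\eta\}$, and the return time tends to a constant. By Theorem 5.1, the measure of these tori tends to $1-6\eta$. Therefore
$$\limsup_{E\to0,\ E\notin\mathcal E}\delta(E)\le6\eta .$$
We conclude by letting $j\to\infty$. ∎

*Proof of Theorem 1.4.* By (1), the double pendula with given $\ell$ form an analytic family parametrized by $\rho\in J_\ell$. Lemma 2.1 and Theorem 4.1 give the two hypotheses of Theorem 1.6. ∎

*Proof of Corollary 1.5.* A non-constant analytic function on a sphere has non-zero differential almost everywhere. So it cannot be a first integral on a level with $\delta(E)<1$, which proves (i).

Away from the equilibrium, $dH\wedge dF$ vanishes exactly where the restriction of $F$ to the energy level is critical. Since $\mathcal E$ has measure zero, (ii) follows by integration over $E$.

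A convergent Birkhoff normalization would make $I_1$ an analytic first integral with $dH\wedge dI_1\neq0$ almost everywhere. This contradicts (ii), and (iii) follows. ∎

## 6. Final remarks

Pérez-Marco [PM] proved a dichotomy for affine families of Hamiltonians with a fixed non-resonant quadratic part: convergence holds either for all parameters or only on a pluripolar set. To deduce divergence from it, one needs a divergent member of the family. In Theorem 1.6 the frequency ratio varies, the hypotheses concern only formal series, and the exceptional set is countable.

The continuation argument of Section 3 follows [AMS], and the use of resonant tori in Section 5 goes back to Poincaré. The new ingredient is Theorem 4.1. It replaces the Melnikov integrals used in [Bu], [D] and [Iv], and it requires neither the mass ratio nor the length ratio to be close to a limiting value.

**Remark 6.1.** For $\sigma\notin\mathcal C_\ell$ there is no independent analytic first integral near the upright equilibrium either. Indeed, the translation $\theta_j\mapsto\theta_j+\pi$ preserves the kinetic energy and changes $V$ into a constant minus $V$. Multiplying the momenta by $i$ then identifies the holomorphic first integrals at the two equilibria. At the stable one, Corollary 1.5(ii) applies to their real and imaginary parts.

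The other two equilibria are saddle-centres, where a local analytic integral exists by a theorem of Moser [M]. Thus, for these parameters, exactly two of the four equilibria are locally analytically integrable.

**Remark 6.2.** Our proof does not identify the set $\mathcal C_\ell$, which may be reducible to the empty set in Theorem 1.4. In particular, it does not decide a prescribed case such as $\sigma=\ell=1$. Nor does it show that the low energy levels have positive topological entropy.
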